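\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,esint,cite}

\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathsf{s}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fr}{\mathfrak{f}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\la}[1]{\langle #1\rangle}
\newcommand{\jump}[1]{[\![#1]\!]}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\PV}{PV}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\title[The Muskat problem under a scale-invariant Rayleigh--Taylor condition]{Well-posedness of the Muskat problem in all dimensions\\ under a scale-invariant Rayleigh--Taylor condition}
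\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the gravity-driven Muskat problem with arbitrary viscosities in $\R^n$, $n\geq2$. The Rayleigh--Taylor condition states that the Laplacian of the pressure is a positive measure. We prove local well-posedness for nondegenerate interfaces whose Reifenberg flatness is small, in all small balls, compared with the ratio between the density of this measure and the local driving field. The initial interface is not assumed to be Lipschitz or a graph, its velocity may be unbounded, and the Rayleigh--Taylor function may vanish. The solution is real-analytic for positive times, and it is global if the condition holds in all balls.
\end{abstract}

\maketitle

\section{Introduction}\label{Sec:1}

This article is concerned with the free boundary problem
\begin{equation}\label{P}
\left\{
\begin{aligned}
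\dv\big((1+a\s)\nabla q-\s e\big)&=0&&\text{in $\R^n$},\\
V&=-\nu\cdot\{\nabla q\}&&\text{on $\Gamma(t)$},\\
\Gamma(0)&=\Gamma_0,
\end{aligned}
\right.
\end{equation}
for $t>0$ and $n\geq2$, which is the Muskat problem without surface tension. Two immiscible fluids with viscosities $\mu_\pm>0$ occupy the regions $\Omega_\pm(t)$ of a homogeneous porous medium, and $\Gamma(t)$ is their interface. We write $\s=\pm1$ in $\Omega_\pm(t)$, $e=(0,\ldots,0,1)$, and
\[
a:=\frac{\mu_--\mu_+}{\mu_-+\mu_+}\in(-1,1).
\]
The unit normal $\nu$ points into $\Omega_+(t)$ and $V$ is the normal velocity. The mean of the two traces on $\Gamma(t)$ is denoted by $\{\cdot\}$, and the $+$ trace minus the $-$ trace by $\jump{\cdot}$. We assume that the constant $\Theta$ of \cite{AM22} is positive; for fluids at rest at infinity this means that the lower fluid is the denser one. Time is scaled so that the constant $C_\Theta$ of \cite{AM22} equals $1$. The function $q$ is the normalized pressure. The Darcy velocity is $v=-(\nabla q-\s e)/(1-a\s)$, and the two equations say that $\dv v=0$ and $V=\nu\cdot v$.

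A \emph{configuration} is a pair of disjoint open sets $\Omega_\pm$ with a common boundary $\Gamma=\R^n\setminus(\Omega_+\cup\Omega_-)$ of measure zero, such that
\begin{equation}\label{slab}
\{\pm y_n>M\}\subset\Omega_\pm
\end{equation}
for some $M\geq1$. We denote it by $\Gamma$. Convergence of configurations means convergence of $\s$ in $L_{1,\rm loc}$. A vector field $G$ \emph{decays} if $\fint_{B_\vr}|G|^2=O(\vr^{-\kappa})$ as $\vr\to\infty$ for some $\kappa>0$. The condition at infinity in \eqref{P} is that $\nabla q-\s e$ decays. With it, every configuration has a pressure $q\in H^1_{\rm loc}(\R^n)$, unique up to a constant (Lemma~\ref{L:ell}).

\subsection*{Reformulation of the Rayleigh--Taylor condition}
A configuration is \emph{regular} if, for some $\gamma\in(0,1)$, the sets $\Omega_\pm$ are the two sides of a rotated ${\rm C}^{1+\gamma}$-graph in a ball around each point of $\Gamma$, with uniform radius and norm. The Rayleigh--Taylor function is then
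\[
\sigma:=\tfrac12\jump{\partial_\nu q}=\nu\cdot e+aV .
\]
A \emph{classical solution} on a time interval is a family of configurations that forms a ${\rm C}^1$-hypersurface in space-time and satisfies the first two equations of \eqref{P}. We also require that, on compact subintervals, it is uniformly regular, satisfies \eqref{slab} uniformly, and has $\inf\sigma>0$.

If $n=2$ and $\Gamma(t)$ is the graph of $f(t)\in W^s_p(\R)$, $s>1+1/p$, then Plemelj's formulas turn \eqref{P} into the system studied in \cite{AM22}; see also \cite{M18}. In that case $\sigma\,(1+(\partial_xf)^2)^{1/2}=1+a\,\partial_tf$.

On a regular interface $\frac12\Delta q=\sigma\,dS$. For an arbitrary configuration we therefore express the Rayleigh--Taylor condition by saying that
\[
\m:=\tfrac12\Delta q\quad\text{is a nonnegative measure.}
\]

\subsection*{Critical quantities for \eqref{P}}
The problem is invariant under $\Gamma(t)\mapsto\lambda^{-1}\Gamma(\lambda t)$. This scaling preserves
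\[
b(x,r):=\fint_{B_r(x)}\nabla q,\qquad w(x,r):=e-a\,b(x,r),\qquad \sigma(x,r):=\frac{\m(B_r(x))}{|B_1^{n-1}|\,r^{n-1}},
\]
where $|B_1^{n-1}|$ is the volume of the unit ball of $\R^{n-1}$. It also preserves the Reifenberg flatness $\beta(x,r)$, which is the least $\beta\geq0$ for which there is a unit vector $\nu$ with
\begin{equation}\label{beta}
\{y\in B_r(x):\ \pm\nu\cdot(y-x)>\beta r\}\subset\Omega_\pm .
\end{equation}
Given $\ve>0$, $\ell\in(0,\infty]$, and $M\geq1$, let $\cA(\ve,\ell,M)$ be the set of configurations that satisfy \eqref{slab}, $\m\geq0$, and, for all $x\in\Gamma$ and $0<r\leq\ell$,
\begin{align}
\beta(x,r)&\leq\ve\min\Big\{1,\frac{\sigma(x,r)}{|w(x,r)|}\Big\},\label{H1}\\
\sigma(x,r)&\geq M^{-1}\min\{1,r\}^{1/2}.\label{H2}
\end{align}
On a regular interface $w(x,r)$ tends, as $r\to0$, to a vector whose normal component is $\sigma(x)$. Tilting the interface by the angle $\beta$ changes this component by up to $\beta|w|$. So \eqref{H1} asks that the roughness seen in a ball be too small to affect the Rayleigh--Taylor sign there. The nondegeneracy condition \eqref{H2} only limits the order of the zeros of $\sigma$.

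\subsection*{Summary of known results}
Local solvability for $a\neq0$ and smooth interfaces was proved in \cite{CCG11,CCG13}, and for $H^2$-graphs in \cite{M18}. All subcritical $L_2$-Sobolev spaces in all dimensions are covered in \cite{NP20}; see also \cite{MP26}. For $n=2$, Abels and Matioc \cite{AM22} proved that \eqref{P} generates a semiflow on the set $\mathcal O\subset W^s_p(\R)$ where $\sigma>0$, for $p\in(1,\infty)$ and $s\in(1+1/p,2)$. They also proved that the solutions become real-analytic.

At critical regularity and for $a\ne0$, global results for small data are given in \cite{GGPS19,N22}. The closest earlier result, and the only one for large critical data known to us, is that of Abels, Matioc, and Walker \cite{AMW26}. It gives local well-posedness in $B^{1+1/p}_{p,1}(\R)$ when $\sigma>0$. In all the large-data results above the interface is of class ${\rm C}^1$, the velocity is bounded, and $\sigma$ is bounded away from zero. Certain corners that persist for some time are studied in \cite{BV14}.

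More is known in two special cases. For $a=0$ the measure $\m$ is explicit, and one can treat data in $H^{3/2}(\R)$ \cite{AN23}, ${\rm C}^1$-data \cite{CNX22}, and small corners \cite{GGHP24}. The one-phase problem has a comparison principle, and interfaces with small Lipschitz constant become smooth \cite{CJK07}. For $0<|a|<1$ neither tool is available.

\subsection*{Main results and strategy of proof}
Our main result is the following.

\begin{thm}\label{MT}
Let $n\geq2$ and $a\in(-1,1)$. There are constants $0<\ve_0<\ve_1$, depending only on $n$ and $a$, such that the following holds for all $\ell\in(0,\infty]$ and $M\geq1$.
\begin{itemize}
\item[(i)] {\em (Well-posedness)} There are $T,\ell',M'>0$ such that, for each $\Gamma_0\in\cA(\ve_0,\ell,M)$, problem \eqref{P} has a classical solution on $(0,T]$ with values in $\cA(\ve_1,\ell',M')$ and with $\Gamma(t)\to\Gamma_0$ as $t\to0$.

Any classical solution with this initial value that stays in some class $\cA(\ve_1,\ell'',M'')$ for small $t$ coincides with it on the common time interval. If the data converge within $\cA(\ve_0,\ell,M)$, the solutions converge locally in ${\rm C}^1$ at each time $t\in(0,T]$.
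\item[(ii)] {\em (Parabolic smoothing)} The set $\{(t,y):0<t<T,\ y\in\Gamma(t)\}$ is a real-analytic hypersurface.
\item[(iii)] {\em (Global existence)} If $\ell=\infty$, the solution exists and is real-analytic for all $t>0$.
\end{itemize}
\end{thm}

The proof also shows that the part of $\Gamma_0$ in a small ball $B_r(x)$ is carried along with velocity $-b(x,r)$, and is smooth at scale $r$ after a time of order $r/\sigma(x,r)$.

\begin{cor}\label{C:1}
Let $\Gamma_0$ be a configuration with $\m\geq0$. Assume that, for some $m\in(0,1]$,
\begin{equation}\label{trans}
\sigma(x,r)\geq m\max\{|w(x,r)|,\,r^{1/2}\}\qquad\text{for all $x\in\Gamma_0$ and small $r$.}
\end{equation}
Then Theorem~\ref{MT} applies if $\sup_{x\in\Gamma_0}\beta(x,r)\leq\ve_0m$ for small $r$. This last condition holds for the graph of every bounded function with gradient in $\rm VMO$. In particular it holds for every function, of any size, in the critical space $W^{1+(n-1)/p}_p(\R^{n-1})$, $1<p<\infty$.
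\end{cor}

Here $\rm VMO$ means that the mean oscillation over balls of radius $r$ tends to zero uniformly as $r\to0$. By the John--Nirenberg and Morrey inequalities, a function with such a gradient is $o(r)$-close to an affine function on each ball of radius $r$. The corollary is therefore immediate from the definition of $\cA$.

Condition \eqref{trans} holds in particular if the velocity is bounded and $\m\geq c\,dS$ with $c>0$. Hence all the data of \cite{AM22} and \cite{AMW26} are admissible. (For the latter, the velocity is a Cauchy integral with bounded traces.) The next result shows that, in every dimension, admissible data may violate either of these two bounds.

\begin{prop}\label{P:cone}
There is $c_0=c_0(n,a)>0$ with the following property. Let $f\in{\rm C}(\R^{n-1})\cap{\rm C}^2(\R^{n-1}\setminus\{0\})$ be bounded and even, with $|\nabla f(y')|+|y'||\nabla^2f(y')|\leq c_0$. Then the graph of $f$ belongs to $\cA(\ve_0,\infty,M)$ for some $M$. If $f(y')=c|y'|$ near $0$, then at the vertex $\sigma$ tends to $\infty$ when $ac>0$ and to $0$ when $ac<0$.
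\end{prop}

\begin{rem}\label{R:1}
\begin{itemize}
\item[(i)] The ratio $\sigma/|w|$ need not be bounded below. For instance, if $a=0$, every bounded graph with small Zygmund seminorm is admissible (Appendix~\ref{Sec:A}).
\item[(ii)] The smallness of $\ve_0$ cannot simply be dropped. For $a=0$ and $n=2$ there are smooth periodic graphs that lose the Rayleigh--Taylor sign in finite time \cite{CCFGL12}. Their small dilates lie in a fixed class $\cA(\ve,\infty,M)$ with large $\ve$, and their lifespans tend to zero.
\item[(iii)] For data in $\mathcal O$ our solution is that of \cite{AM22}, by Lemma~\ref{L:class}. We do not prove that critical Sobolev norms are propagated, and we do not claim that \eqref{H1} is necessary for solvability.
\end{itemize}
\end{rem}

We first show that \eqref{H1} forces the pressure to be close, at every small scale, to a piecewise affine function with a positive kink. We then glue the corresponding moving planes into an approximate solution and write the true solution as a graph over it. The main difficulty is that the number $A=\min\{1,\sigma/|w|\}$ may be arbitrarily small. In units where $\sigma=r=1$, a normal displacement of size $A$ changes the pressure by an amount of order one, while the normal velocity must be known up to $o(A)$. This precision comes from a cancellation in the normal component of the single layer potential (Lemma~\ref{L:null}).

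Several ideas are borrowed. The gluing of planes goes back to Reifenberg \cite{R60}, and Hershkovits \cite{H17} used such approximations for the mean curvature flow. For fixed point arguments in scale-invariant spaces see \cite{KL12}. A local time scale similar to $r/\sigma$ occurs in \cite{CJK07}. Lemma~\ref{L:ell} is a perturbation argument in the spirit of \cite{CP98}. Uniqueness is obtained by restarting the flow, as in \cite{B94}, and analyticity by the parameter trick of \cite{An90,ES96}, which is also used in \cite{AM22}.

\subsection*{Organization of the paper}
Section~\ref{Sec:2} contains the elliptic estimates and the analysis of the initial data. In Section~\ref{Sec:3} we construct the approximate solution and study the pressure of nearby interfaces. In Section~\ref{Sec:4} we solve the resulting evolution equation and prove Theorem~\ref{MT}. The examples are verified in Appendix~\ref{Sec:A}.

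\section{Preliminaries}\label{Sec:2}

\subsection*{Notation}
We write $y=(y',y_n)$, $\la y=1+|y|$, $\s_\flat=\operatorname{sign}y_n$, $\Lambda=(-\Delta_{y'})^{1/2}$, and
\[
\|G\|_{x,\vr}:=\Big(\fint_{B_\vr(x)}|G|^2\Big)^{1/2},\qquad \|G\|_\vr:=\|G\|_{0,\vr}.
\]
The norm of ${\rm C}^\gamma_\pm$ is the sum of the H\"older norms in the two phases. We fix a smooth cut-off function $\chi$, equal to $1$ on $B_4$ and supported in $B_8$, and put $\chi_R=\chi(\cdot/R)$.

Fix $\gamma\in(0,1)$. Constants $C,c$ depend only on $n,a,\gamma$, whereas $C_*$ may also depend on $\ve,\ell,M$. The letter $\omega$ denotes a quantity that depends only on $\ve,n,a,\gamma$, satisfies $\omega\geq\ve$, and tends to zero with $\ve$. We write $\omega_K$ if it also depends on a parameter $K$. The letter $\delta$ denotes a positive exponent that can be taken as small as we wish by decreasing $\ve$ and increasing $C$ and $\omega$. All of these may change from line to line, finitely many times.

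Throughout, $\ve$ is small in terms of $n,a,\gamma$. If $\ell<\infty$, the time $T$ is small in terms of $n,a,\gamma,\ve,\ell,M$. If $\ell=\infty$, then $T$ is arbitrary and the radii $\ell_1,\ell_2,r_*$ below are infinite.

Let
\[
k(z):=\frac{2z}{|\mathbb S^{n-1}||z|^n},\qquad k_r(z):=\fint_{B_r(z)}k=\frac{2z}{|\mathbb S^{n-1}|\max\{|z|,r\}^n},
\]
so that $\frac12k$ is the gradient of the fundamental solution of $\Delta$. If $\nabla u$ is a measure with $R^{-n}|\nabla u|(B_R)\to0$ as $R\to\infty$, then
\begin{equation}\label{green}
\nabla u=\tfrac12\lim_{R\to\infty}k*(\chi_R\Delta u).
\end{equation}
Indeed, apply the Helmholtz decomposition to $\chi_R\nabla u$. The terms containing $\nabla\chi_R$ are $O(R^{-n}|\nabla u|(B_{8R}))$ on bounded sets.

\subsection*{The transmission problem}
We use the Schauder estimate for transmission problems \cite{LU68,D21}. Let $\Gamma\cap B_2$ be a graph with ${\rm C}^{j+1+\gamma}$-norm at most $1$, where $j\geq0$, and let $\dv((1+a\s)\nabla u)=\dv G+g\,dS$ in $B_2$. Then
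\begin{equation}\label{schauder}
\|\nabla u\|_{{\rm C}^{j+\gamma}_\pm(B_1)}\leq C_j\big(\|\nabla u\|_2+\|G\|_{{\rm C}^{j+\gamma}_\pm(B_2)}+\|g\|_{{\rm C}^{j+\gamma}(\Gamma\cap B_2)}\big).
\end{equation}
Here $\|\nabla u\|_2$ is the mean over $B_2$ defined above.

The flat case is explicit. Let $u\in W^1_{1,\rm loc}$ solve $\dv((1+a\s_\flat)\nabla u)=0$, and put $\bar y=(y',-y_n)$. On $\{y_n>0\}$ the functions $u(y)-u(\bar y)$ and $(1+a)u(y)+(1-a)u(\bar y)$ extend harmonically by odd and even reflection, respectively. So $\nabla u$ is locally bounded. If $u$ is an entire solution and the mean of $|\nabla u|$ over $B_\vr$ is $o(\vr)$, then $u$ is affine on each half-space.

\begin{lemma}\label{L:ell}
Let $\Gamma$ be a configuration satisfying \eqref{slab}.
\begin{itemize}
\item[(i)] If $G\in L_{2,\rm loc}$ decays, then $\dv((1+a\s)\nabla u)=\dv G$ has a solution with decaying gradient, unique up to a constant. The pressure exists and satisfies $\|\nabla q-\s e\|_{x,\vr}\leq C(M)\vr^{-1/4}$ for $|x_n|\leq M$ and $\vr\geq1$. If configurations with the same $M$ converge, then their pressure gradients converge in $L_{2,\rm loc}$.
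\item[(ii)] There are $c>0$ and $r_*=r_*(n,a,\ell,M)>0$ with the following property. If $|x_n|\leq M$, $r\leq r_*$, and $\beta(x,\vr)\leq c$ for $r\leq\vr\leq\ell$, then
\[
\sup_{\vr\geq r}(\vr/r)^{1/4}\|\nabla u\|_{x,\vr}\leq C\sup_{\vr\geq r}(\vr/r)^{3/8}\|G\|_{x,\vr}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Given $\kappa>0$, there is $\vartheta\in(0,1/2)$ such that solutions of the homogeneous equation in $B_\vr(x)$ satisfy
\begin{equation}\label{onestep}
\|\nabla u\|_{x,\vartheta\vr}\leq\vartheta^{-\kappa}\|\nabla u\|_{x,\vr}
\end{equation}
whenever $\beta(x,\vr)$ is small in terms of $\kappa$. Otherwise a normalized sequence of counterexamples converges weakly in $H^1$, and by Caccioppoli's inequality strongly in $H^1_{\rm loc}$, to a solution of the flat problem. Its gradient is bounded by $C$ on the half ball, which is a contradiction if $\vartheta^{-\kappa}>C$.

For $|x_n|\leq M$ we have $\beta(x,\vr)\leq2M/\vr$. Iterating \eqref{onestep} gives, for every $\kappa>0$,
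\begin{equation}\label{decay}
\|\nabla u\|_{x,\vr}\leq C(\kappa,M)(R/\vr)^\kappa\|\nabla u\|_{x,R},\qquad 1\leq\vr\leq R .
\end{equation}
This proves uniqueness.

In the situation of (ii), iteration gives $\|\nabla u\|_{x,\vr}\leq C(R/\vr)^{1/32}\|\nabla u\|_{x,R}$ for $r\leq\vr\leq R\leq\ell$. For $R>\ell$ the same holds with a constant depending on $\ell$ and $M$, which is at most $(R/r)^{1/32}$ if $r_*$ is small. Normalize $x=0$, $r=1$, and $\|G\|_\vr\leq\vr^{-3/8}$ for $\vr\geq1$. Then homogeneous solutions satisfy $\|\nabla u\|_\vr\leq CR^{1/16}\|\nabla u\|_R$ for $1\leq\vr\leq R$.

Let $u_j$ be the finite energy solution whose source is the restriction of $G$ to $B_{2^j}\setminus B_{2^{j-1}}$ (to $B_1$ if $j=0$). Then
\[
\|\nabla u_j\|_\vr\leq
\begin{cases}
C(2^j/\vr)^{n/2}\,2^{-3j/8}&\text{if }2^j\leq4\vr,\\
C\,2^{j/16-3j/8}&\text{if }2^j>4\vr .
\end{cases}
\]
Summation over $j$ proves (ii). With \eqref{decay} in place of the above estimate, the same sum gives existence in (i).

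The function $q-|y_n|$ solves the equation with the source $\big((\s-\s_\flat)-a(\s\s_\flat-1)\big)e$, which is bounded and supported in $\{|y_n|\leq M\}$. This gives the existence of $q$ and its bound. The continuity statement follows from this bound, uniqueness, and Caccioppoli's inequality.
\end{proof}

\subsection*{Frames}
Let $\Gamma_0\in\cA(\ve,\ell,M)$, and denote the associated objects by $\s_0,q_0,\m_0$. A \emph{frame} $\fr$ consists of a point $x\in\Gamma_0$, a radius $r$, and a vector $\nu$ that realizes $\beta(x,r)$ in \eqref{beta}. We attach to it
\[
b=b(x,r),\qquad\sigma=\sigma(x,r),\qquad A=A(x,r):=\min\{1,\sigma/|w(x,r)|\},
\]
and we call $r/\sigma$ its \emph{age}. With a rotation $O$ such that $O\nu=e$, set
\begin{equation}\label{frame}
\tau=\frac{\sigma t}{r},\qquad\hat y=\frac{O(y-x+tb)}{r},\qquad\hat q=\frac{q-b\cdot y}{\sigma r},\qquad\hat e=\frac{Ow(x,r)}{\sigma}.
\end{equation}
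The first two equations of \eqref{P} keep their form in these variables, with $e$ replaced by $\hat e$. When we work \emph{in the frame}, we use these variables and omit all hats except the one on $\hat e$. The initial objects are transformed at $t=0$ and regarded as independent of $\tau$. In the frame,
\[
|\hat e|\leq1/A,\qquad\beta(0,1)\leq\ve A,\qquad\fint_{B_1}\nabla q_0=0 .
\]

\begin{lemma}\label{L:kink}
There is $\ell_1=\ell_1(n,a,\ve,\ell,M)>0$ such that, in every frame of radius at most $\ell_1$,
\[
\int_{B_8}|\nabla q_0-\s_\flat e|+|\hat e\cdot e-1|\leq\omega .
\]
\end{lemma}

\begin{proof}
Fix $x\in\Gamma_0$ and let $E(r):=\fint_{B_r(x)}|\nabla q_0-b(x,r)|$. Testing $\Delta q_0$ with a cut-off function gives $\sigma(x,r/2)\leq CE(r)$. Call $r$ \emph{good} if $r\leq\ve\ell$ and
\[
E(\vr)\leq2E(r)(\vr/r)^{3/4}\qquad\text{for all $\vr\geq r$.}
\]

\noindent{\em Step 1.} Consider a sequence of configurations and good radii with $\ve\to0$. Use the variables \eqref{frame} with $E(r)$ in place of $\sigma$. For $\vr\geq1/2$ we have
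\[
\fint_{B_\vr}|\nabla q_0|+\sigma(0,\vr)+|w(0,\vr)-\hat e|\leq C\vr^{3/4}.
\]
By \eqref{H1}, $(1+|\hat e|)\beta(0,\vr)\to0$, locally uniformly in $\vr\geq1/2$. The normal at radius $\vr$ differs from $e$ by at most $C(\vr)(\beta(0,\vr)+\beta(0,1))$. Hence
\[
(1+|\hat e|)(\s_0-\s_\flat)\to0\qquad\text{in $L_{1,\rm loc}$.}
\]
Subharmonic functions that are bounded in $L_{1,\rm loc}$ are precompact in $W^1_{1,\rm loc}$ \cite[Section~3.2]{Ho94}. So, along a subsequence and after subtracting constants, $q_0\to q_\infty$ in $W^1_{1,\rm loc}$. The equation shows that $\hat e\cdot e$ has a limit $c_\infty$ and that $q_\infty-c_\infty|y_n|$ solves the homogeneous flat problem. Thus $q_\infty$ is affine on each half-space. It is subharmonic, its gradient has mean zero on $B_1$, and $\fint_{B_1}|\nabla q_\infty|=1$. Therefore $\nabla q_\infty=\s_\flat e$ and $c_\infty=1$.

The measures $\m_0\geq0$ converge weakly to the surface measure on $\{y_n=0\}$. Consequently $\sigma(0,\vr)\to1$ and $E(\vr)\to1$, locally uniformly in $\vr\geq1/2$. It follows that, if $\ve$ is small and $r$ is good, then the assertion holds for all radii in $[r/2,r]$, and $r/2$ is good.

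\noindent{\em Step 2.} It remains to find a good radius that is at least $\ell_1$. If $\ell=\infty$, all large radii are good, since $E(\vr)\to1$ by Lemma~\ref{L:ell}. If $\ell<\infty$, the function $\vr^{-3/4}E(\vr)$ is at most $C_*$ for $\vr\geq\ve\ell$. By \eqref{H2} it is at least $c\vr^{-1/4}/M$ for small $\vr$. If $\ell_1$ is small, its maximum over $[\ell_1,\infty)$ is thus attained at a radius smaller than $\ve\ell$, and this radius is good.
\end{proof}

From now on all frames have radius at most $\ell_1$. In a given frame we introduce the layers
\begin{align*}
\cS&:=\{y:\ |y-z|\leq C\la z^\delta\text{ and }|y_n-z_n|\leq\omega A\la z^\delta\text{ for some }z\in\Gamma_0\},\\
\cT&:=\{y:\ \dist(y,\Gamma_0)\leq C\la y^\delta\}.
\end{align*}
The next lemma holds for any choice of $C,\omega,\delta$ in these definitions, with larger values in its conclusions.

\begin{lemma}\label{L:frames}
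There is $\ell_2=\ell_2(n,a,\ve,\ell,M)>0$ such that the following holds in every frame $\fr$ of radius at most $\ell_2$. Let $\tilde\fr$ be a second frame, with data expressed in the variables of $\fr$, and let $D:=(1+\tilde r+|\tilde x|)^2/\tilde r$. Then
\begin{gather}
|\log\tilde\sigma|+|\log(\tilde A/A)|\leq\omega\log D,\qquad|\tilde b|\leq\omega D^\delta,\label{F1}\\
|\tilde\nu-e|+|\tilde b_n|\leq\omega AD^\delta.\label{F2}
\end{gather}
Moreover, for $\vr\geq1$,
\begin{gather}
|y_n-z_n|\leq\omega A\vr^\delta(1+|y-z|)\qquad\text{for $y,z\in\cS\cap B_\vr$},\label{F3}\\
\m_0(B_\vr)+\int_{\cT\cap B_\vr}(1+|\nabla q_0|^2)\leq C\vr^{n-1+\delta}.\label{F4}
\end{gather}
\end{lemma}

\begin{proof}
{\em Step 1.} Call $\tilde\fr$ a neighbour of $\fr$ if $B_{\tilde r}(\tilde x)\subset B_1$ and $\tilde r\geq1/4$. Lemma~\ref{L:kink} and $\m_0\geq0$ then give $\tilde\sigma=1+O(\omega)$ and $\tilde b=O(\omega)$, hence $\tilde A/A=1+O(\omega)$. Comparing the two inclusions \eqref{beta} gives $|\tilde\nu-e|\leq C\ve A$.

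Two arbitrary frames are joined by at most $C\log D$ such steps: double the radius up to the order of $1+\tilde r+|\tilde x|$, change the centre, and halve the radius down to $\tilde r$. Summation gives \eqref{F1} and the bound for $\tilde\nu$, provided that the chain stays below the radius $\ell_1$.

Suppose that it does not, so that $\ell<\infty$. We return for a moment to the original variables. At radius $\ell_1$ the quantities $\sigma^{\pm1}$, $A^{-1}$, and $|b|$ are at most $C_*$, by Lemma~\ref{L:ell} and \eqref{H2}. At radius $r\leq\ell_1$ we therefore have
\begin{equation}\label{crude}
\sigma+\sigma^{-1}+A^{-1}+|b|\leq C_*(\ell_1/r)^\omega .
\end{equation}
On the other hand $D\geq c\,(\ell_1/r)(\ell_1/\tilde r)$. If $r\leq\ell_2$ and $\ell_2$ is small, then \eqref{F1} and \eqref{F2} follow from \eqref{crude}, since all constants $C_*$ are absorbed by $\omega\log D$ and $\omega D^\delta$. In the same way, whenever a ball below is too large to be a frame, the estimate in question follows from \eqref{crude} and Lemma~\ref{L:ell}\,(i) after decreasing $\ell_2$.

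\noindent{\em Step 2.} For $y,z\in\Gamma_0$, use \eqref{H1} in the ball with centre $y$ and radius $1+|y-z|$, together with Step~1. This gives \eqref{F3} on $\Gamma_0$, and hence on $\cS$.

The bound for $\m_0(B_\vr)$ is contained in \eqref{F1}. For $d\leq1$, balls of radius $d$ centred in $\Gamma_0\cap B_{C\vr}$ have mass at least $cd^{n-1+\delta}\vr^{-\delta}$. By counting disjoint balls,
\[
|\{\dist(\cdot,\Gamma_0)\leq d\}\cap B_\vr|\leq C\vr^{n-1+\delta}d^{1-\delta},\qquad|\cT\cap B_\vr|\leq C\vr^{n-1+\delta}.
\]
Let $y\in B_\vr$ have distance $d>0$ from $\Gamma_0$. Apply Lemma~\ref{L:kink} in the frame of radius $2d$ at a nearest point, and use the mean value property. This gives $|\nabla q_0(y)|\leq C\vr^\delta(1+d^{-\delta})$, and \eqref{F4} follows.

\noindent{\em Step 3.} By Green's formula, $b(x,r)-b(x,R)=\int(k_r-k_R)(x-y)\,d\m_0(y)$. Using this at both centres and letting $R\to\infty$, we get
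\[
\tilde b=\int\big(k_{\tilde r}(\tilde x-y)-k_1(-y)\big)\,d\m_0(y).
\]
For a neighbour we have $|\tilde x_n|\leq\ve A$, and $|y_n|\leq\omega A\la y^{1+\delta}$ on $\Gamma_0$. So the last component of the integrand is at most $\omega A\la y^{-n+\delta}$, and $|\tilde b_n|\leq\omega A$ by \eqref{F4}. We sum along the chain, using \eqref{F1} and the bound for the normals of the intermediate frames. This gives the remaining part of \eqref{F2}.
\end{proof}

We say that $\fr$ is a \emph{frame at time $t$} if its age lies in $[t/2,2t]$. Doubling the radius multiplies the age by $2+O(\omega)$. So for $t\leq T$ every point of $\Gamma_0$ is the centre of such a frame. By \eqref{crude}, their radii and the vectors $tb$ tend to zero uniformly as $t\to0$. For $t$ in a compact subset of $(0,T]$ the radii are bounded above and below.

If the ages of $\fr$ and $\tilde\fr$ are comparable, then \eqref{F1} gives
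\begin{equation}\label{change}
D\leq C\la{\tilde x}^3,\qquad \tilde r^{\pm1}+\tilde\sigma^{\pm1}+(\tilde A/A)^{\pm1}\leq C\la{\tilde x}^\delta .
\end{equation}
In the frame $\fr$, the moving centre of $\tilde\fr$ is $\tilde x-\tau\tilde b=\tilde x+O(\omega\la{\tilde x}^\delta)$. Hence a bound that holds near the origin in all frames at time $t$ can be transferred to one fixed frame, at the cost of a factor $C\la y^\delta$. We call this a \emph{change of frame}.

\section{On the pressure near an approximate solution}\label{Sec:3}

\subsection*{The approximate solution}
For each dyadic time $2^m\leq2T$ choose, by Vitali's lemma, frames $\fr_j$ at time $2^m$ such that the balls $B_{r_j}(x_j)$ cover $\Gamma_0$ and the balls $B_{r_j/5}(x_j)$ are disjoint. Let $\theta\geq0$ be smooth, equal to $1$ on $[1,2]$, and supported in $(1/2,4)$. To $\fr_j$ we assign the weight and the height function
\[
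\zeta_j:=\theta(2^{-m}t)\,\chi\Big(\frac{y-x_j+tb_j}{5r_j}\Big),\qquad h_j:=\nu_j\cdot(y-x_j+tb_j).
\]
On $\{\sum\zeta_j>1/2\}$, where the sum runs over all generations, let $h^*,b^*,\sigma^*,A^*$ be the averages of $h_j,b_j,\sigma_j,A_j$ with the weights $\zeta_j$. We set $\Gamma^*(t):=\{h^*(t,\cdot)=0\}$.

\begin{lemma}\label{L:ref}
The sets $\Gamma^*(t)$, $0<t\leq T$, are regular configurations, and they form a smooth hypersurface $\mathcal M$ in space-time.
\begin{itemize}
\item[(i)] In every frame of age at most a fixed multiple of $T$, and on every fixed compact subset of $\{\tau>0,\ |y_n|\leq\tau\}$, the following holds in ${\rm C}^6$ for $t\leq T$:
\[
h^*=y_n+O(\omega A),\qquad b^*=O(\omega),\qquad\sigma^*=1+O(\omega),\qquad A^*=A(1+O(\omega)).
\]
Here $\omega$ depends on the compact set. In each fixed ball, $\Gamma^*(t)$ is a graph of size $O(\omega A)$ in ${\rm C}^6$.
\item[(ii)] Each point of $\Gamma^*(t)$ lies in $B_{1/2}$ in some frame at time $t$. In every frame at time $t$ we have $\Gamma^*(t)\subset\cS$ and $\s^*=\s_0$ outside $\cS$. For $1\leq\vr\leq c\ell_1/r$, the flatness of $\Gamma^*(t)$ in $B_\vr$ is at most $\omega A(0,\vr)$.
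\end{itemize}
\end{lemma}

\begin{proof}
Work in a frame $\fr$. By \eqref{F1} and \eqref{change}, only boundedly many weights $\zeta_j$ meet a fixed compact subset of $\{\tau>0\}$, and their frames have bounded $D$. For these frames,
\[
h_j=\nu_j\cdot(y-x_j+\tau b_j)=y_n+O(\omega A)
\]
by \eqref{F2} and \eqref{F3}.

By \eqref{beta}, every point of a bounded part of $\{y_n=0\}$ is $O(\omega A)$-close to $\Gamma_0$, and the centres move by $O(\omega)$. The generation with $2^m\leq t\leq2^{m+1}$ has radii $r_j\geq(1-\omega)\tau/4$. Therefore $\sum\zeta_j\geq1$ for $|y_n|\leq\tau$. This proves (i), the regularity of $\mathcal M$, and the first claim in (ii). The inclusion $\Gamma^*(t)\subset\cS$ follows from \eqref{F1}, \eqref{F2}, and \eqref{change}.

The complement of a closed embedded hypersurface in $\R^n$ has a unique two-colouring in which the colour changes across the hypersurface and is $+$ at the top. This defines $\s^*$. To compare it with $\s_0$, repeat the construction with $b_j$ replaced by $\vartheta b_j$ in the frame $\fr$, where $\vartheta\in[0,1]$. The relative velocities are multiplied by $\vartheta$, so the above estimates persist and we obtain an isotopy of hypersurfaces inside $\cS$. For $\vartheta=0$, \eqref{beta} shows that the colouring is given by the sign of $h^*$ near $\Gamma_0$ and by $\s_0$ elsewhere, and that the two agree outside $\cS$. The colours outside $\cS$ do not change during the isotopy.

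Finally, by \eqref{F2} and \eqref{H1}, the set $\cS\cap B_\vr$ lies within $\omega A(0,\vr)\vr+\omega A\vr^\delta$ of the plane of the frame with centre $0$ and radius $C\vr$. Since $A\leq CA(0,\vr)\vr^\delta$, the last claim follows.
\end{proof}

Let $\n$ be the unit normal of $\Gamma^*(t)$, and let $q^*$ and $\m^*$ be its pressure and its Rayleigh--Taylor measure. A change of frame and \eqref{F4} give, in every frame at time $t$,
\begin{equation}\label{area}
|\n-e|\leq\omega A\la y^\delta,\qquad\mathcal H^{n-1}(\Gamma^*(t)\cap B_\vr)\leq C\vr^{n-1+\delta}\quad(\vr\geq1).
\end{equation}
By Lemma~\ref{L:ref}\,(ii), Lemma~\ref{L:ell}\,(ii) applies to $\Gamma^*(t)$ at the origin of each such frame.

\subsection*{A cancellation in the single layer potential}
The next lemma gains the factor $A$ for densities that are merely bounded.

\begin{lemma}\label{L:null}
In a frame at time $t$, consider the following functions of $x\in\Gamma^*(t)\cap B_1$.
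\begin{itemize}
\item[(i)] If $g$ is bounded, then $\int_{\Gamma^*(t)}\chi(y)\,\n(x)\cdot k(x-y)g(y)\,dS(y)$ has ${\rm C}^\gamma$-norm at most $\omega A\|g\|_{L_\infty(B_8)}$.
\item[(ii)] Let $\mathfrak n=\dv H$ be a signed measure on $\cS$ with $|\mathfrak n|(B_\vr)\leq\vr^{n-1+\delta}$ and $\|H\|_\vr\leq\vr^{-1/4}$ for $\vr\geq1$. Then
\[
\lim_{R\to\infty}\int(\chi_R-\chi)(y)\,\n(x)\cdot k(x-y)\,d\mathfrak n(y)
\]
has ${\rm C}^1$-norm at most $\omega A$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma~\ref{L:ref}\,(i), the kernel in (i) is at most $\omega A|x-y|^{2-n}$, and its tangential $x$-derivatives are at most $\omega A|x-y|^{1-n}$. This implies (i).

Let $\phi(y)$ be $\n(x)\cdot k(x-y)$ or one of its tangential $x$-derivatives. We have $\n-e=O(\omega A)$ in ${\rm C}^1(\Gamma^*(t)\cap B_1)$. So \eqref{F3} gives, for $y,z\in\cS$ in the annulus $\{\vr\leq|y|\leq4\vr\}$ with $\vr\geq4$,
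\[
|\phi(y)|\leq\lambda\vr,\qquad|\phi(y)-\phi(z)|\leq\lambda(1+|y-z|),\qquad\text{where }\lambda:=\omega A\vr^{-n+\delta}.
\]
Let $\tilde\phi(y):=\inf_z(\phi(z)+\lambda|y-z|)$, with $z$ ranging over this part of $\cS$. The function $\tilde\phi$ is $\lambda$-Lipschitz on $\R^n$, and it differs from $\phi$ by at most $\lambda$ on that set. If $\psi$ is a dyadic cut-off function supported in the annulus, then
\[
\Big|\int\psi\phi\,d\mathfrak n\Big|\leq\lambda|\mathfrak n|(B_{4\vr})+\Big|\int\nabla(\psi\tilde\phi)\cdot H\Big|\leq C\lambda\big(\vr^{n-1+\delta}+\vr^{n-1/4}\big).
\]
The sum over dyadic $\vr$ is at most $\omega A$.
\end{proof}

\begin{lemma}\label{L:press}
In every frame at time $t$:
\begin{itemize}
\item[(i)] $\|\nabla q^*-\nabla q_0\|_\vr\leq C\vr^{-1/4}$ for $\vr\geq1$;
\item[(ii)] $\|\nabla q^*-\s^*e\|_{{\rm C}^3_\pm(B_K)}\leq\omega_K$ for each fixed $K$;
\item[(iii)] $\|\n\cdot\{\nabla q^*\}\|_{{\rm C}^\gamma(\Gamma^*(t)\cap B_1)}\leq\omega A$.
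\end{itemize}
\end{lemma}

\begin{proof}
(i) The gradient of $u:=q^*-q_0$ decays, and
\[
\dv((1+a\s^*)\nabla u)=\dv\big((\s^*-\s_0)\hat e\big)-a\dv\big((\s^*-\s_0)\nabla q_0\big).
\]
The first source is too large in $L_2$ when $A$ is small, so we rewrite it. Let $\varphi$ be a radial mollifier supported in $B_1$, and let $H:=(1+a\s_0)\nabla q_0$. Since $\dv(\s_0\hat e)=\dv H$ and $\dv(\s^*\hat e)=2\hat e\cdot\n\,dS$, we have $\dv((\s^*-\s_0)\hat e)=\dv(G_1+G_2+G_3)$ with
\[
G_1:=\varphi*\big((\s^*-\s_0)\hat e\big),\qquad G_2:=\varphi*H-H,\qquad G_3:=(k-k*\varphi)*(\hat e\cdot\n\,dS).
\]
By the mean value property, all three fields are supported in $\cT$.

By \eqref{F3}, $|\cS\cap B_1(y)|\leq CA\la y^\delta$, and so $|G_1|\leq C\la y^\delta$. The fields $G_2$ and $(\s^*-\s_0)\nabla q_0$ are controlled by \eqref{F4}. Lemma~\ref{L:kink} and \eqref{area} give $|\hat e\cdot\n|\leq C\la y^\delta$, whence
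\[
|G_3(y)|\leq C\la y^\delta\big(1+|\log\dist(y,\Gamma^*(t))|\big).
\]
The total source $G$ thus satisfies $\|G\|_\vr\leq C\vr^{-1/2+\delta}$, and Lemma~\ref{L:ell}\,(ii) applies.

(ii) Take a sequence of frames with $\ve\to0$. By Lemmas~\ref{L:kink} and~\ref{L:frames}, $\nabla q_0\to\s_\flat e$ weakly in $L_{2,\rm loc}$. Moreover $\dv((1+a\s^*)\nabla q^*)=2\hat e\cdot\n\,dS$, and $\hat e\cdot\n\to1$ locally in ${\rm C}^5$. By (i) and \eqref{schauder}, $\nabla q^*$ is locally bounded in ${\rm C}^{3+\gamma}_\pm$. Any limit of $q^*-|y_n|$ solves the homogeneous flat problem and has a decaying gradient, so it is constant. This proves (ii).

(iii) By (ii), \eqref{area}, and a change of frame, $\m^*$ has a positive density and $\m^*(B_\vr)\leq C\vr^{n-1+\delta}$. We apply \eqref{green} to $u$. We also use $\nabla q_0(x)=\int(k(x-y)-k_1(-y))\,d\m_0(y)$, which follows as in Step~3 of Lemma~\ref{L:frames}. This gives
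\begin{align*}
\{\nabla q^*\}(x)={}&\PV\int\chi\,k(x-y)\,d\m^*-\int\chi\,k_1(-y)\,d\m_0\\
&+\int(1-\chi)\big(k(x-y)-k(-y)\big)\,d\m_0+\lim_{R\to\infty}\int(\chi_R-\chi)\,k(x-y)\,d(\m^*-\m_0).
\end{align*}
Multiply by $\n(x)$. The first and the last term are covered by Lemma~\ref{L:null}, because $\m^*-\m_0=\frac12\Delta u$. In the other two terms the integrands and their tangential $x$-derivatives are at most $\omega A\la y^{-n+\delta}$, by \eqref{F3}. Now \eqref{F4} completes the proof.
\end{proof}

\subsection*{The pressure of a nearby interface}
For a function $\eta$ on $\Gamma^*(t)$, let $\|\eta\|_{\gamma,t}$ and $\|\eta\|_{1+\gamma,t}$ be the suprema, over all frames at time $t$, of its ${\rm C}^\gamma$- and ${\rm C}^{1+\gamma}$-norms on $\Gamma^*(t)\cap B_1$. In the rest of this section we write $\|\eta\|=\|\eta\|_{1+\gamma,t}$. Put
\[
N:=t\sigma^*A^*\nabla h^*,\qquad\Gamma^\eta:=\{y+\eta(y)N(y):\ y\in\Gamma^*(t)\}.
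\]
In a frame, $N=A(\tau e+O(\omega))$.

We extend $\eta$ so that it is constant along the normals of $\Gamma^*(t)$. We then multiply it by a cut-off function of $h^*/(t\sigma^*)$ that equals $1$ near $0$ and is supported in $[-1/10,1/10]$. The support of this cut-off is called the \emph{tube}. It lies in $\cT$ and is covered by the unit balls of the frames at time $t$. Set
\[
\Upsilon:=\eta N,\qquad X:={\rm id}+\Upsilon,\qquad\mathsf J:=\det(\nabla X)(\nabla X)^{-1},\qquad\mathsf B:=\mathsf J(\nabla X)^{-\top}.
\]
In each frame at time $t$ we have $\|\Upsilon\|_{{\rm C}^{1+\gamma}(B_2)}\leq CA\|\eta\|$. For small $\|\eta\|$, the map $X$ is a diffeomorphism of $\R^n$ that takes $\Gamma^*(t)$ to $\Gamma^\eta$. Let $q^\eta$ be the pressure of $\Gamma^\eta$ and define $u$ by
\begin{equation}\label{defu}
q^\eta\circ X=q^*+b^*\cdot\Upsilon+u .
\end{equation}
The function $u$ does not change when a linear function is subtracted from both pressures and its gradient is subtracted from $b^*$. So \eqref{defu} holds in all frames. In a frame $\fr$ we put
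\[
|u|_\fr:=\|\nabla u\|_{{\rm C}^\gamma_\pm(B_1)}+\sup_{\vr\geq1}\vr^{1/4}\|\nabla u\|_\vr .
\]

\begin{lemma}\label{L:pert}
For $\|\eta\|\leq c$ we have $u=\sum_{m\geq1}u_m$, where $u_m$ is $m$-linear in $\eta$. In every frame $\fr$ at time $t$,
\[
|u_1|_\fr\leq C\|\eta\|,\qquad|u_m|_\fr\leq A(C\|\eta\|)^m\quad(m\geq2).
\]
Moreover, for each fixed $K\geq2$,
\begin{equation}\label{lin}
\big\|\n\cdot\{\nabla u_1\}-\tau A\Lambda(\chi_K\eta)\big\|_{{\rm C}^\gamma(\Gamma^*(t)\cap B_1)}\leq A(CK^{-1/2}+\omega_K)\|\eta\|,
\end{equation}
where $\Gamma^*(t)\cap B_{8K}$ is parametrized by $y'$.
\end{lemma}

\begin{proof}
{\em Step 1.} In a frame, the pulled-back equation is $\dv((1+a\s^*)\mathsf B\nabla u)=\dv G$, where
\[
G:=\s^*(\mathsf J-I)\hat e-(1+a\s^*)\big((\mathsf B-I)\nabla q^*+\mathsf B\nabla(b^*\cdot\Upsilon)\big).
\]
The field $G$ depends on the frame, but its divergence does not. Expand $\mathsf J$, $\mathsf B$, and $G$ in powers of $\eta$, and define $u_m$ recursively, by Lemma~\ref{L:ell}\,(i), as the solution of
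\begin{equation}\label{rec}
\dv((1+a\s^*)\nabla u_m)=\dv\Big(G_m-(1+a\s^*)\sum_{i=1}^{m-1}\mathsf B_i\nabla u_{m-i}\Big).
\end{equation}
All sources are supported in the tube. There, by a change of frame and Lemma~\ref{L:press}\,(ii),
\begin{gather*}
|\mathsf J_i|+|\mathsf B_i|\leq(C\|\eta\|)^i(A\la y^\delta)^{\min\{i,2\}},\qquad|\nabla u_i|\leq C\la y^\delta\sup_{\tilde\fr}|u_i|_{\tilde\fr},\\
|\nabla q^*|+|\nabla^2q^*|+|b^*|+|\nabla b^*|\leq C\la y^\delta .
\end{gather*}
Since $|\hat e|\leq1/A$, we get $|G_1|\leq C\|\eta\|\la y^\delta$ and $|G_m|\leq A(C\|\eta\|)^m\la y^\delta$ for $m\geq2$. On $B_2$ the corresponding bounds hold in ${\rm C}^\gamma_\pm$.

A field that is supported in the tube and bounded by $\la y^\delta$ has mean at most $C\vr^{-3/8}$ on $B_\vr$, by \eqref{F4}. Lemma~\ref{L:ell}\,(ii) and \eqref{schauder} therefore give $|u_1|_\fr\leq C\|\eta\|$ and
\[
|u_m|_\fr\leq CA\Big((C\|\eta\|)^m+\sum_{i=1}^{m-1}(C\|\eta\|)^i\sup_{\tilde\fr}|u_{m-i}|_{\tilde\fr}\Big),\qquad m\geq2 .
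\]
The asserted bounds follow by induction, and the same argument bounds the polarized forms. The sum of the series solves the equation and has a decaying gradient. By uniqueness it equals $u$.

\noindent{\em Step 2.} The first variation of $q^\eta$ off the interface is
\[
\dot q:=u_1+(b^*-\nabla q^*)\cdot\Upsilon .
\]
It is harmonic in both phases and of class ${\rm C}^{1+\gamma}_\pm$. Write $\m^*=\varsigma\,dS$, so that $\jump{\nabla q^*}=2\varsigma\n$. Then $\jump{\dot q}=-2g$ with $g:=\varsigma(\n\cdot N)\eta$. We have
\[
|g|\leq CA\|\eta\|\la y^\delta,\qquad\|g-\tau A\eta\|_{{\rm C}^{1+\gamma}(\Gamma^*(t)\cap B_{8K})}\leq\omega_KA\|\eta\|.
\]
By Lemma~\ref{L:press}\,(ii), the functions $\n\cdot\{\nabla\dot q\}$ and $\n\cdot\{\nabla u_1\}$ differ by at most $\omega A\|\eta\|$ in ${\rm C}^\gamma(\Gamma^*(t)\cap B_1)$.

Let $H$ be the piecewise gradient of $\dot q$. Then $\|H\|_\vr\leq C\|\eta\|\vr^{-1/4}$ and $\dv H=2\psi\,dS$ with $|\psi|\leq C\|\eta\|\la y^\delta$. Off the interface, \eqref{green} gives
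\[
H=\nabla\mathcal Dg+\lim_{R\to\infty}k*(\chi_R\psi\,dS),\qquad\nabla\mathcal Dg(x):=-\int\nabla_x\big(\n(y)\cdot k(x-y)\big)g(y)\,dS(y).
\]
By Lemma~\ref{L:null}, the single layer term contributes at most $\omega A\|\eta\|$ to $\n\cdot\{H\}$. By \eqref{area}, the double layer term with density $(1-\chi_K)g$ contributes at most $CAK^{-1+\delta}\|\eta\|$.

It remains to consider $\mathcal D(\chi_Kg)$. On a plane it equals $-\s_\flat\exp(-|y_n|\Lambda)(\chi_Kg)$, and its normal derivative is $\Lambda(\chi_Kg)$. In our case the support of the density is flattened by a diffeomorphism that is $\omega_K$-close to the identity in ${\rm C}^3$ and equals the identity outside a ball. The pulled-back potential minus the flat one has no jump. It solves a Poisson equation whose source is the divergence of $O(\omega_K)$ times the piecewise gradient of the potential. By the energy estimate and \eqref{schauder}, its gradient is at most $\omega_KA\|\eta\|$ in ${\rm C}^\gamma_\pm(B_2)$. This proves \eqref{lin}.
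\end{proof}

\section{The abstract evolution problem}\label{Sec:4}

Define $U$ as the sum of $-b^*$ and the multiple of $\nabla h^*$ for which $D_t:=\partial_t+U\cdot\nabla$ annihilates $h^*$. Then $D_t$ is tangent to $\mathcal M$. In a frame, locally in ${\rm C}^2$,
\begin{equation}\label{U}
U=O(\omega),\qquad\n\cdot U=O(\omega A),\qquad D_\tau N=A(e+O(\omega)).
\end{equation}
The vector $\mathsf J^\top\n$ is normal to $\Gamma^\eta$. So the family $\Gamma^{\eta(t)}$ moves with the normal velocity prescribed in \eqref{P} if and only if
\begin{equation}\label{EV}
tD_t\eta=\cF(\eta):=-t\,\frac{\mathsf J^\top\n\cdot(U+\eta D_tN)+\n\cdot\{\mathsf B\nabla(q^\eta\circ X)\}}{\mathsf J^\top\n\cdot N}.
\end{equation}
This equation has the same form in every frame.

Let $\mathbb E_0$ be the space of continuous functions on $\mathcal M$ with finite norm $\sup_t\|\eta\|_{\gamma,t}$. Let $\mathbb E_1$ be the space of ${\rm C}^1$-functions on $\mathcal M$ with finite norm $\sup_t(\|\eta\|_{1+\gamma,t}+\|tD_t\eta\|_{\gamma,t})$.

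\begin{lemma}\label{L:F}
On the ball of radius $c$ in $\mathbb E_1$ we have $\cF=\sum_{m\geq0}\cF_m$, where $\cF_m$ is $m$-linear with values in $\mathbb E_0$. Moreover $\|\cF_0\|\leq\omega$ and $\|\cF_m\|\leq C^m$ for $m\geq1$, with bounds at time $t$ that involve only $\|\eta\|_{1+\gamma,t}$. In every frame at time $t$,
\begin{equation}\label{F1lin}
\big\|\cF_1\eta+\eta+\tau\Lambda(\chi_K\eta)\big\|_{{\rm C}^\gamma(\Gamma^*(t)\cap B_1)}\leq(CK^{-1/2}+\omega_K)\|\eta\|_{1+\gamma,t}.
\end{equation}
\end{lemma}

\begin{proof}
Insert \eqref{defu} into the numerator of \eqref{EV} and expand in a frame. The constant term is $\n\cdot U+\n\cdot\{\nabla q^*\}$, which is $O(\omega A)$ by \eqref{U} and Lemma~\ref{L:press}\,(iii).

The linear terms of $\mathsf J$ and $\mathsf B$ are $O(A\|\eta\|)$, while $U$, $b^*$, and $\{\nabla q^*\}$ are $O(\omega)$. Hence the linear term of the numerator is
\[
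A\eta+\n\cdot\{\nabla u_1\}+O(\omega A\|\eta\|).
\]
By Lemma~\ref{L:pert}, its term of degree $m\geq2$ is at most $A(C\|\eta\|)^m$. The denominator is $\tau A$ times a power series with constant term $1+O(\omega)$ and with coefficients bounded by $C^m$. Division and \eqref{lin} give the estimates.

Finally, $\cF(\eta)$ is continuous on $\mathcal M$ by Lemma~\ref{L:ell}\,(i) and \eqref{schauder}. The coefficients are then continuous too, as limits of difference quotients.
\end{proof}

\begin{lemma}\label{L:iso}
The operator $\mathcal L:=tD_t-\cF_1:\mathbb E_1\to\mathbb E_0$ is an isomorphism, and $\|\mathcal L^{-1}\|\leq C$.
\end{lemma}

\begin{proof}
{\em Step 1.} Consider $L:=\tau\partial_\tau+1+\tau\Lambda$ on $(0,\tau_1]\times\R^{n-1}$. We use the flat versions of $\mathbb E_1$ and $\mathbb E_0$, in which the H\"older norms at time $\tau$ are taken at length scale $\tau$. Since $L\eta=(\partial_\tau+\Lambda)(\tau\eta)$ and $\tau\eta\to0$ as $\tau\to0$, the operator $L$ is injective. Its inverse is
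\[
L^{-1}G(\tau)=\frac1\tau\int_0^\tau\exp(-(\tau-\tau')\Lambda)G(\tau')\,d\tau'.
\]
It is bounded uniformly in $\tau_1$. On $(0,\tau/2)$ one uses the smoothness of the Poisson kernel. On $(\tau/2,\tau)$ one uses that $\exp(-\tau\Lambda)$ has norm at most $C\exp(-c2^j\tau)$ on the $j$-th Littlewood--Paley block in $L_\infty$.

\noindent{\em Step 2.} Fix a large $K$. We choose a partition $\sum_i\theta_i^2=1$ on $\mathcal M$ in which each $\theta_i$ is a product of two factors. The first factor belongs to a partition in time that is subordinate to the intervals $(K^{m-1},K^{m+1})$ and has $t\partial_t$-derivatives of size $O(1/\log K)$. The second is obtained by normalizing the cut-offs $\chi$ of a Vitali family of frames at time $K^{m+3}$. The overlap of the supports is bounded independently of $K$.

In the frame of $\theta_i$, its support lies in $\{K^{-4}/2\leq\tau\leq2K^{-2},\ |y|\leq8\}$. We parametrize $\mathcal M$ near this set by $(\tau,y')$. By Lemmas~\ref{L:frames} and~\ref{L:ref}, the charts of the frames at the current time differ from this chart by similarities, up to errors $O(\omega_K)$. So the norms are uniformly equivalent to the flat ones, and $\tau D_\tau$ differs from $\tau\partial_\tau$ by an operator of norm $\omega_K$.

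The function $\theta_i$ varies on the spatial scale $1$, whereas the norms are taken at scales $\tau\leq2K^{-2}$. The kernel representation of $\Lambda$ shows that $\tau[\Lambda,\theta_i]$ has norm at most $C\tau|\log\tau|$. Hence
\[
\|[L,\theta_i]\|\leq\lambda:=C/\log K+\omega_K .
\]
Removing the cut-off $\chi_K$ in \eqref{F1lin} costs $C/K$. Therefore
\[
\|L(\theta_i\eta)-\theta_i\mathcal L\eta\|\leq C\lambda\|\eta\|_{\mathbb E_1}.
\]
Step~1 now gives $\|\eta\|_{\mathbb E_1}\leq C\|\mathcal L\eta\|_{\mathbb E_0}+C\lambda\|\eta\|_{\mathbb E_1}$.

Next let $\mathcal PG:=\sum_i\theta_iL^{-1}(\theta_iG)$, so that $\|\mathcal P\|\leq C$. Apply \eqref{F1lin} to $\mathcal PG$ in a frame at time $t$. The support of $\chi_K$ meets a number of patches that is bounded independently of $K$. Each of them contributes $\theta_i^2G+O(\lambda\|G\|)$. Thus $\|\mathcal L\mathcal P-I\|\leq C\lambda$. We choose first $K$ and then $\ve$ so that $C\lambda\leq1/2$, and the claim follows.
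\end{proof}

To obtain statements that do not depend on the choice of $\Gamma^*$, we say that a family $\Gamma(t)$, $0<t\leq T$, \emph{$\rho$-follows} $\Gamma_0$ if the following holds for each $t$:
\begin{itemize}
\item[(a)] in every frame at time $t$, the set $\Gamma(t)\cap B_2$ is a graph $y_n=Af(y')$ with $\|f\|_{{\rm C}^{1+\gamma}}\leq\rho$;
\item[(b)] every point of $\Gamma(t)$ lies in $B_1$ in one of these frames.
\end{itemize}
In the stretched coordinate $y_n/A$ we have $N=\tau e+O(\omega)$. By the implicit function theorem, for small $\rho$ such a family is of the form $\Gamma^{\eta(t)}$ with $\|\eta\|_{1+\gamma,t}\leq C(\rho+\omega)$. Conversely, a family $\Gamma^{\eta(t)}$ with $\|\eta\|_{1+\gamma,t}\leq\omega$ satisfies (a) and (b) with $\rho=\omega$. It even satisfies (a) in each fixed ball and for $\tau$ in each fixed compact range.

\begin{prop}\label{P:ex}
There are $\ve_\gamma,\rho_\gamma>0$, depending only on $n,a,\gamma$, with the following property. Let $\ve\leq\ve_\gamma$ and $\Gamma_0\in\cA(\ve,\ell,M)$, and let $T$ be as in Section~\ref{Sec:2}.
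\begin{itemize}
\item[(i)] There is a classical solution $S(t)\Gamma_0$ on $(0,T]$ that $\omega$-follows $\Gamma_0$. It tends to $\Gamma_0$ as $t\to0$ and takes values in $\cA(\omega,\ell',M')$, where $\ell'$ and $M'$ depend on $\Gamma_0$ only through $\ve,\ell,M$.
\item[(ii)] On each interval $(0,T']\subset(0,T]$, it is the only classical solution that $\rho_\gamma$-follows $\Gamma_0$.
\item[(iii)] If $\Gamma_{0,j}\to\Gamma_0$ in $\cA(\ve,\ell,M)$, then $S(t)\Gamma_{0,j}\to S(t)\Gamma_0$ locally in ${\rm C}^1$.
\end{itemize}
\end{prop}

\begin{proof}
{\em Step 1.} Equation \eqref{EV} is equivalent to
\[
\eta=\mathcal L^{-1}\Big(\cF_0+\sum_{m\geq2}\cF_m(\eta)\Big).
\]
By Lemmas~\ref{L:F} and~\ref{L:iso}, the right-hand side is a contraction on a ball in $\mathbb E_1$ whose radius depends only on $n,a,\gamma$. Its fixed point has norm at most $\omega$. We set $S(t)\Gamma_0:=\Gamma^{\eta(t)}$.

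By Lemmas~\ref{L:press} and~\ref{L:pert}, in each frame at time $t$ its pressure satisfies
\begin{equation}\label{qsol}
\nabla q=\s e+O(\omega)\ \text{ on each fixed ball},\qquad\|\nabla q-\nabla q_0\|_\vr\leq C\vr^{-1/4}\quad(\vr\geq1).
\end{equation}
In particular, its Rayleigh--Taylor function is $1+O(\omega)$ there, and we have a classical solution. The statements of Lemma~\ref{L:ref}\,(ii) carry over to it. In the original variables, the layer $\cS$ shrinks to $\Gamma_0$ on bounded sets as $t\to0$, and $tb\to0$. So the initial value is attained.

A classical solution that $\rho_\gamma$-follows $\Gamma_0$ corresponds to a ${\rm C}^1$-solution of \eqref{EV} with $\|\eta\|_{1+\gamma,t}\leq C(\rho_\gamma+\omega)$. The equation then bounds $tD_t\eta$. If $\rho_\gamma$ is small, $\eta$ lies in the above ball. This proves (ii).

\noindent{\em Step 2.} We verify \eqref{H1} and \eqref{H2} at a point $x\in S(t)\Gamma_0$. Choose a frame at time $t$ with $|x|\leq1$, and mark the quantities of $\Gamma_0$ with a subscript $0$. Let $K$ be a large fixed number. For $\vr\leq K$, \eqref{qsol} gives
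\[
\beta(x,\vr)\leq\omega A,\qquad\sigma(x,\vr)=1+O(\omega),\qquad|w(x,\vr)|\leq2/A .
\]
For $K\leq\vr\leq c\ell_1/r$, the error $C\vr^{-1/4}$ in \eqref{qsol} is small compared with $\sigma_0(0,\vr)\geq c\vr^{-\delta}$. Testing $\Delta q$ with a cut-off function and using Lemmas~\ref{L:kink} and~\ref{L:ref}\,(ii), we find
\[
\beta(x,\vr)\leq\omega A_0(0,\vr),\qquad\sigma(x,\vr)\geq c\,\sigma_0(0,\vr),\qquad|w(x,\vr)|\leq|w_0(0,\vr)|+C\sigma_0(0,\vr).
\]
So \eqref{H1} holds with $\omega$ in place of $\ve$, and \eqref{H2} holds with $CM$ in place of $M$. The slab in \eqref{slab} grows by at most $C\sup(r+t|b|)$, where the supremum is taken over the frames at time $t$. This completes the proof of (i). If $\ell=\infty$, the constant $M'$ also depends on $T$.

\noindent{\em Step 3.} Let $\Gamma_{0,j}\to\Gamma_0$. By \eqref{beta}, the interfaces converge locally in the Hausdorff distance. By Lemma~\ref{L:ell}\,(i), the pressure gradients converge in $L_{2,\rm loc}$ and the measures converge weakly. Consider frames of $\Gamma_{0,j}$ whose centres and radii converge. Their vectors $b$ converge to that of the corresponding frame of $\Gamma_0$. Asymptotically, their values of $\sigma$ and $A$ agree with those of this frame up to factors $1+O(\omega)$, and their normals agree up to $O(\ve A)$.

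On compact subintervals of $(0,T]$ the solutions $S(t)\Gamma_{0,j}$ are uniformly regular and have bounded normal velocities. So a subsequence converges locally in ${\rm C}^1$ at each time. By Lemma~\ref{L:ell}\,(i) and \eqref{schauder}, the limit is a classical solution. By the convergence of the frames, it $\omega$-follows $\Gamma_0$. In view of (ii) it equals $S(t)\Gamma_0$.
\end{proof}

We next treat solutions that are classical up to the initial time.

\begin{lemma}\label{L:class}
Let $\Gamma(t)$ be a classical solution on $[0,t_1]$. It is determined by $\Gamma(0)$, and it equals $S(t)\Gamma(0)$ for small $t$, where $S$ is defined with the exponent $1/2$. Its space-time interface is real-analytic for $0<t<t_1$.
\end{lemma}

\begin{proof}
{\em Step 1.} We may assume that the H\"older exponent $\gamma$ of the solution is at most $1/2$. By \eqref{schauder}, $\nabla q$ is bounded and piecewise H\"older continuous. So for every $\ve>0$ all the $\Gamma(t)$ lie in one class $\cA(\ve,\ell,M)$. In the small frames, $\sigma^{\pm1}$, $A^{-1}$, and $b$ are bounded independently of $\ve$.

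The normal and the traces of $\nabla q$ are uniformly continuous in $(t,x)$. Indeed, take two sequences of points on the space-time interface whose distance tends to zero. After horizontal translations, subsequences of the corresponding configurations converge to the same regular configuration. Lemma~\ref{L:ell}\,(i) and \eqref{schauder} then give the same limits.

For a frame of $\Gamma(0)$ with centre $x$ and radius $r\to0$, we have $b=\{\nabla q\}(x)+o(1)$ and $\nu=\nu(x)+o(1)$, uniformly in $x$. Hence its moving plane has the normal velocity $V(0,x)+o(1)$. It follows that, in the frames at time $t$ and in each fixed ball, $\Gamma(t)$ is a graph with ${\rm C}^{1+\gamma}$-norm $o(1)$ as $t\to0$. Property (b) holds as well, because $\Gamma(t)$ lies within $O(t)$ of $\Gamma(0)$. So $\Gamma(t)$ $o(1)$-follows $\Gamma(0)$.

The solution $S(t)\Gamma(0)$ constructed with the exponent $1/2$ also $o(1)$-follows $\Gamma(0)$, since $\ve$ is arbitrary. By Proposition~\ref{P:ex}\,(ii) with the exponent $\gamma$, the two agree for small $t$. Consequently, the set of times at which two classical solutions agree is open to the right. It is also closed, which proves uniqueness.

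\noindent{\em Step 2.} For $(\lambda,\xi)\in\R\times\R^n$ near $(1,0)$, the family $\Gamma(\lambda t)+t\xi$ moves with the normal component of $-\lambda\{\nabla q\}+\xi$. By Step~1, it $\rho$-follows $\Gamma(0)$ on a short interval $(0,T]$, with $\rho=o(1)+O(|\lambda-1|+|\xi|)$. Hence it equals $\Gamma^{\eta_{\lambda,\xi}(t)}$. The function $\eta_{\lambda,\xi}$ is a small solution of \eqref{EV} with the last term of the numerator replaced by
\[
\lambda\,\n\cdot\{\mathsf B\nabla(q^\eta\circ X)\}-\mathsf J^\top\n\cdot\xi .
\]
Since $\sigma^{-1}$, $A^{-1}$, and $b$ are bounded, the modified $\cF$ is analytic in $(\eta,\lambda,\xi)$ with values in $\mathbb E_0$, and it is affine in $(\lambda,\xi)$. The fixed point map remains a contraction for parameters near $(1,0)$. By the analytic implicit function theorem, $(\lambda,\xi)\mapsto\eta_{\lambda,\xi}\in\mathbb E_1$ is analytic.

Fix $(t,y)\in\mathcal M$ and restrict $\xi$ to $N(t,y)^\perp$. Then
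\[
(\lambda,\xi)\mapsto\big(\lambda t,\ y+\eta_{\lambda,\xi}(t,y)N(t,y)-t\xi\big)
\]
is an analytic immersion of an $n$-dimensional neighbourhood of $(1,0)$ into the space-time interface. So the latter is analytic for $0<t<T$. The estimates in Step~1 are uniform with respect to the starting time. Restarting slightly before any given time, we obtain analyticity on $(0,t_1)$.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem~\ref{MT}]
Take $\gamma=1/2$ and $\ve_1:=\ve_\gamma$. Choose $\ve_0<\ve_1$ so small that, for $\ve=\ve_0$, the number $\omega$ in Proposition~\ref{P:ex}\,(i) is at most $\ve_1$.

\noindent{\em Well-posedness.} Existence and continuous dependence are contained in Proposition~\ref{P:ex}. Let $\tilde\Gamma(t)$ be a second solution as in (i). After decreasing $\ell''$ and increasing $M''$, the class $\cA(\ve_1,\ell'',M'')$ contains $\Gamma_0$ and $\tilde\Gamma(t_0)$ for all small $t_0>0$. Proposition~\ref{P:ex} provides an existence time that is common to this class. By Lemma~\ref{L:class}, there is $T''>0$, independent of $t_0$, such that
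\[
\tilde\Gamma(t_0+t)=S(t)\tilde\Gamma(t_0)\qquad\text{for $0<t\leq T''$.}
\]
Letting $t_0\to0$ and using Proposition~\ref{P:ex}\,(iii), we get $\tilde\Gamma(t)=S(t)\Gamma_0$ for small $t$. By Lemma~\ref{L:class} the two solutions agree as long as both exist.

\noindent{\em Parabolic smoothing.} Apply Lemma~\ref{L:class} on $[t_0,T]$ for each $t_0>0$.

\noindent{\em Global existence.} If $\ell=\infty$, the time $T$ in Proposition~\ref{P:ex} is arbitrary. The solutions obtained for different $T$ agree by Proposition~\ref{P:ex}\,(ii).
\end{proof}

\appendix
\section{Verification of the examples}\label{Sec:A}

\begin{proof}[Proof of Proposition~\ref{P:cone}]
After a vertical translation we have $f(0)=0$. Below, $o(1)$ refers to $c_0\to0$ and is uniform in $r$. By uniqueness, $q$ is even in $y'$. Therefore $b(0,r)$ is vertical, and $w(0,r)=W(r)e$ with a scalar $W(r)$. Consider the statement
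\begin{equation}\label{ind}
W(r)>0\quad\text{and}\quad\|\nabla q-b(0,r)\|_\vr\leq2W(r)(\vr/r)^{1/2}\quad\text{for all $\vr\geq r$.}
\end{equation}
It holds for large $r$ by Lemma~\ref{L:ell}\,(i).

Assume it for some $r$, and normalize as in \eqref{frame} with $\nu=e$ and with $W(r)$ in place of $\sigma$. Then $\hat e=e$. As $c_0\to0$, the normalized pressures are precompact in $H^1_{\rm loc}$. Every limit solves the flat problem, and its gradient has mean zero on $B_1$ and grows sublinearly. So this gradient is $\s_\flat e$. Hence
\begin{equation}\label{conefield}
\nabla q=b(0,r)+W(r)(\s e+o(1))
\end{equation}
in the $L_2$-mean on $B_{Kr}$, for each fixed $K$. It follows that $W(\tilde r)=(1+o(1))W(r)$ for $\tilde r\in[r/2,r]$, and that \eqref{ind} holds for $r/2$.

By induction, \eqref{conefield} holds for all $r>0$. By \eqref{schauder} it holds pointwise for $r/2\leq|y|\leq r$. Thus $\sigma(y)=(1+o(1))W(|y|)>0$ on $\Gamma\setminus\{0\}$. Since $q\in H^1_{\rm loc}$, its Laplacian has no part supported at the origin, and $\m\geq0$.

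For $x\in\Gamma$ and $r>0$, both $\sigma(x,r)$ and $|w(x,r)|$ are comparable to $W(|x|+r)$. Moreover $\beta(x,r)\leq Cc_0$, and $W(r)\geq M^{-1}\min\{1,r\}^{1/2}$ for some $M$. This gives \eqref{H1} and \eqref{H2}, after increasing $M$.

Finally, let $f(y')=c|y'|$ near $0$. For small $r$, Green's formula gives
\[
W(r/2)-W(r)=\frac{2a}{|\mathbb S^{n-1}|}\int_{B_r}y_n\Big(\frac1{\max\{|y|,r/2\}^n}-\frac1{r^n}\Big)\,d\m(y).
\]
The integral lies between two fixed positive multiples of $cW(r)$. Hence $W(r)$ tends to $\infty$ as $r\to0$ if $ac>0$, and to $0$ if $ac<0$.
\end{proof}

\begin{proof}[Proof of Remark~\ref{R:1}\,{\rm(i)}]
For $a=0$ we have $w=e$, and on a graph $\m$ is the image of the Lebesgue measure $dy'$. Let $f$ be bounded with small Zygmund seminorm. On each ball of radius $r$ it is $\ve r$-close to an affine function, with $\ve$ small. The slope $p$ of this function satisfies $|p|\leq C_*+C\ve\log^+(1/r)$.

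For $x$ on the graph we get $\beta(x,r)\leq C\ve/\la p$. The ball $B_r(x)$ contains the part of the graph over the set
\[
\{|y'-x'|<r/2,\ |p\cdot(y'-x')|<r/4\},
\]
so $\sigma(x,r)\geq c/\la p$. Thus \eqref{H1} and \eqref{H2} hold with $C\ve$ in place of $\ve$ and with $\ell=\infty$.
\end{proof}

\end{document}
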